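# Almost existence of closed characteristics in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a closed connected cooriented hypersurface in any symplectic 4-manifold. We prove that almost every nearby level carries a closed characteristic, unless $Y$ is a circle bundle over $T^2$ on which the symplectic class is irrational. All of these exceptions occur. As consequences, we disprove a conjecture of Usher and answer one of his questions.

## 1. Introduction

A *closed characteristic* on a hypersurface $Y\subset(M,\Omega)$ is a closed leaf of $\ker\Omega|_Y$. On a regular energy level these are the periodic orbits. The *almost existence problem* asks whether almost every level near $Y$ carries one. We settle it in dimension four.

All objects are smooth. A real cohomology class is *rational* if it is a real multiple of a class with rational coefficients, and *irrational* otherwise. In particular, $0$ is rational.

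**Theorem 1.** *Let $Y$ be a closed connected 3-manifold, $I$ an open interval, and $\Omega$ a symplectic form on $I\times Y$. Let $Z$ be the set of $s\in I$ for which $\{s\}\times Y$ has no closed characteristic. If $Z$ has positive measure, then $Y$ is a principal circle bundle over $T^2$ and $[\Omega|_Y]$ is irrational.*

*Conversely, every irrational class on every such bundle arises from an $\Omega$ with $Z=I$.*

**Corollary 2.** *Let $(M,\Omega)$ be a symplectic 4-manifold in which the areas of embedded tori span a $\mathbb Q$-vector space of dimension at most one. Let $H:M\to\mathbb R$ be smooth. For almost every $c$, every compact component of $H^{-1}(c)$ contains a nonconstant periodic orbit.*

This covers all exact and all rational symplectic 4-manifolds. Examples are the standard $T^4$ and the ordinary and magnetic cotangent bundles of all closed surfaces.

Usher [U, §1] calls a symplectic form on a closed connected manifold *aperiodic* if some nonconstant Hamiltonian has no nonconstant periodic orbit. He asked whether aperiodicity is invariant under deformation. He also conjectured that every closed symplectic 4-manifold with $b^+>1$ admits an aperiodic form.

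**Corollary 3.** *Aperiodicity is not deformation invariant, and Usher's conjecture is false.*

**Corollary 4.** *Every nowhere zero volume-preserving vector field on a closed oriented 3-manifold is a $C^\infty$ limit of volume-preserving vector fields that have a periodic orbit.*

### Previous results

Almost existence in $\mathbb R^{2n}$ is due to Hofer–Zehnder and Struwe, and it holds wherever the Hofer–Zehnder capacity is finite [HZ, S]. This includes closed 4-manifolds with $b^+=1$, by work of Lu and Li–Liu (see [U]). Holomorphic curves give further results [FH], including Prasad's two orbits on almost every compact regular level in $\mathbb R^4$ [P]. In cotangent bundles, almost existence is known under conditions on the base or on the position of the hypersurface; see [BDHO] and its references. All these results use the ambient manifold.

For an arbitrary ambient 4-manifold, the known theorems restrict the hypersurface instead. Taubes [T1] treated contact type. Hutchings–Taubes [HT] treated stable hypersurfaces other than torus bundles; see also [R, CR]. Theorem 1 contains both statements, because a stable hypersurface has a collar whose levels all have the same characteristics. Without stability, Taubes [T2] showed that an exact flow of nonzero helicity is not uniquely ergodic. That argument gives an invariant measure, which need not come from a closed orbit.

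Counterexamples on circle bundles over $T^2$ are due to Zehnder [Z] and Usher [U]. What is new in Theorem 1 is that no other manifold or class admits a counterexample, with no ambient or stability hypothesis. We do not claim finiteness of any capacity.

### Method

Our argument resembles the cut-and-pair scheme of Gerig [G]. He cuts a symplectic 4-manifold along a hypersurface around a Lagrangian torus. One side gives a class in monopole Floer homology. The other gives a functional that equals $1$ on the empty orbit set. Taubes's correspondence and the composition law then express the outcome through classical Seiberg–Witten invariants.

We cut a collar along its middle level and compose the Floer maps of its two halves. If $Z$ has positive measure, only the monopole corresponding to the empty orbit set survives, with coefficient $1$. This constrains the Seiberg–Witten invariants of $Y$ enough to identify it.

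Embedded contact homology is unavailable here, so we work directly with monopoles. The main new analytic ingredient is Proposition 8, a spectral flow estimate that is *linear* in the energy. For the action $\mathcal A$, Taubes's parameter $r$ and the level $s$, it gives
$$|\partial_r\mathcal A|\le Kr^{-3/2}|\partial_s\mathcal A|.$$
Since $r^{-3/2}$ is integrable, a small change in $s$ compensates for sending $r$ to infinity.

Lemma 5 and the differentiation in $r$ follow [T1, T2]. Varying the level is in the spirit of [S] and [KT]. The use of finite covers follows [FV].

## 2. The equations

Write $\Omega=ds\wedge\lambda_s+\omega_s$, so that $d\omega_s=0$ and $\partial_s\omega_s=d\lambda_s$. Orient $Y$ by $\lambda_s\wedge\omega_s>0$. Write $[\omega]$ for the common class of the $\omega_s$.

The set $Z$ is Borel, since having a closed characteristic of length at most $n$ is a closed condition on $s$. **Through §5 we assume that $Z$ has positive measure.** Translate $s$ so that $0\in Z$ is a density point of $Z$.

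If $[\omega]=0$, put $\operatorname{hel}(s)=\int\nu_s\wedge\omega_s$, where $d\nu_s=\omega_s$. Its derivative is $2\int\lambda_s\wedge\omega_s>0$, so we may choose the density point with $\operatorname{hel}(0)\ne0$. From now on $s$ lies in a small compact interval around $0$.

Fix a metric on $Y$ and a spin$^c$ structure $\mathfrak s$ with spinor bundle $\mathbb S$. Let $\rho$ be Clifford multiplication as in [KM], and put $\gamma=-i\rho$. Then
$$\gamma(b)\gamma(b')=\langle b,b'\rangle+i\gamma(*(b\wedge b')).\tag{1}$$
Define the real 1-form $\tau(\psi)$ by $\langle\tau(\psi),b\rangle=\langle\gamma(b)\psi,\psi\rangle$. It satisfies $|\tau(\psi)|=|\psi|^2$ and $\gamma(\tau(\psi))\psi=|\psi|^2\psi$.

Write spin$^c$ connections as $B_0-ia$ with $a$ real. Let $F=F_0+da$ be $i/2$ times the curvature of $\det\mathbb S$, so that $[F]=\pi c_1(\mathfrak s)$. Choose $B_0$ with $F_0$ harmonic. Then
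$$D_a=D_0+\gamma(a),\qquad D_a^2=\nabla^*\nabla-\gamma(*F)+\tfrac14\mathrm{scal}.\tag{2}$$
Put $\operatorname{cs}(a)=\int a\wedge(F+F_0)$.

### The perturbation

Let $\mathfrak s_*$ be the spin$^c$ structure that has a spinor $\psi$ with $\tau(\psi)=*\omega_0$, and let $\kappa$ be its form $F_0$. For $p=(r,s)$ with $r$ large, set
$$\omega_p=\omega_s-\kappa/r,\qquad v=*\omega_p,\qquad h=|v|>0.$$
Choose a spinor $\psi_*$ for $\mathfrak s_*$ with $\tau(\psi_*)=v$, depending smoothly on $(1/r,s)$ up to $1/r=0$.

The divergence of $\tau(\psi)$ is $2\operatorname{Re}\langle D_0\psi,i\psi\rangle$. Since $v$ is coclosed, $D_0\psi_*$ is pointwise orthogonal to $i\psi_*$. The map $b\mapsto\gamma(b)\psi_*$ is an isomorphism onto $(i\psi_*)^\perp$. Hence there is a unique $a_*$ with $D_{a_*}\psi_*=0$, and it is also smooth in $(1/r,s)$.

For any $\mathfrak s$, define
$$L_p(a,\Psi)=\tfrac12\operatorname{cs}(a)+\tfrac12\int\langle D_a\Psi,\Psi\rangle-\int a\wedge(r\omega_s+da_*).$$
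We call its critical points *solutions*. With $\Psi=\sqrt{2r}\,\psi$, they satisfy
$$D_a\psi=0,\qquad *F=r(v-\tau(\psi))+*(\kappa+da_*).\tag{3}$$
When $\mathfrak s=\mathfrak s_*$, the pair $x_*(p)=(a_*,\sqrt{2r}\,\psi_*)$ is a solution. We call it and its gauge transforms *canonical*.

Split $\psi=\alpha+\beta$ into the $+h$ and $-h$ eigenspaces of $\gamma(v)$. Define
$$u=h-|\psi|^2,\qquad E=1+r\int_Y|u|.$$
We call $E$ the *energy*. In §§2–3, $r$ is large, and the constants $c,C>0$ are independent of $p$ and of the solution. Unmarked norms $\|\cdot\|$ are $L^2$ norms.

**Lemma 5.** *Every solution satisfies:*

1. *$u\ge-C/r$ and $|\beta|^2\le C(|u|/r+r^{-2})$;*
2. *$|\nabla^j\psi|\le Cr^{j/2}$ for $j=0,1,2$;*
3. *$\|\nabla\psi\|^2\le CE$;*
4. *$F=r(u/h)\omega_p+G$, where $|G|\le Cr^{1/2}$ and $\|G\|^2\le CE$. In particular, $\int|F|\le CE$.*

*Proof.* By (2) and (3),
$$\nabla^*\nabla\psi+r(|\psi|^2-\gamma(v))\psi=O(|\psi|).\tag{4}$$
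Pairing with $\psi$ gives, with $\Delta=d^*d$,
$$\tfrac12\Delta u+r|\psi|^2u=|\nabla\psi|^2+2rh|\beta|^2+O(1+|\psi|^2).\tag{5}$$
At a negative minimum of $u$ we have $|\psi|^2\ge h$, so $u\ge-C/r$. Thus $\psi$ is bounded, and integrating (5) gives item 3.

The projection onto the $\beta$ summand has bounded derivatives, independently of $a$. Project (4) and pair with $\beta$ to get
$$\tfrac12\Delta|\beta|^2+r(|\psi|^2+h/2)|\beta|^2\le C_1r^{-1}(|\nabla\psi|^2+1).$$
Therefore $z=|\beta|^2-C_1u/r-C_2/r^2$ satisfies
$$\tfrac12\Delta z+r|\psi|^2z\le-\tfrac12rh|\beta|^2+(C_3-C_2|\psi|^2)/r,$$
with $C_3$ independent of $C_2$. At a positive maximum of $z$ the left side is nonnegative. If $|\psi|^2\ge h/2$ there, the right side is negative for large $C_2$. Otherwise $|\beta|^2>C_1h/(2r)$, and the right side is negative for large $r$. So $z\le0$, which proves item 1.

Rescale a ball of radius $r^{-1/2}$ to unit size. The curvature and $\psi$ are then bounded, and elliptic bootstrapping of (3) in a local Coulomb gauge gives item 2. Finally, $v-\tau(\psi)=(u/h)v+O(|\beta|)$. Hence $|G|\le C(1+r|\beta|)$, and item 4 follows from item 1. ∎

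### The Hessian

At any configuration $x=(a,\Psi)$, the infinitesimal gauge action is $\mathbf d\phi=(d\phi,i\phi\Psi)$. The extended Hessian
$$\mathcal H_x=\begin{pmatrix}\operatorname{Hess}L_p&\mathbf d\\ \mathbf d^*&0\end{pmatrix}$$
does not depend on $p$. It acts on triples $(b,\phi,\eta)$ consisting of a 1-form, a function and a spinor.

It is a sum of two operators. The first is
$$(b,\phi,\eta)\mapsto(*db+d\phi,\ d^*b,\ D_a\eta).$$
The second is $T+T^*$, where $T(b,\phi)=\gamma(b)\Psi+i\phi\Psi$. The second has square $|\Psi|^2$, and by (1) it anticommutes with the symbol of the first. Therefore
$$\|\mathcal H_xy\|^2\ge\|\nabla y\|^2+\int\Big(|\Psi|^2-C\big(1+|F|+|\nabla\Psi|\big)\Big)|y|^2.\tag{6}$$

**Lemma 6.** *The solution $x_*(p)$ is nondegenerate. There is $\varepsilon_0>0$ such that every solution with $\max u\le\varepsilon_0$ is canonical.*

*Proof.* At $x_*$, inequality (6) gives
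$$\|\nabla y\|+r^{1/2}\|y\|\le C\|\mathcal H_{x_*}y\|.\tag{7}$$
This proves nondegeneracy.

Suppose $x$ is a solution with $\max u\le\varepsilon_0$. Then $\alpha$ is nowhere zero, so $\mathfrak s=\mathfrak s_*$. Choose the gauge in which $\alpha$ is a positive multiple of $\psi_*$. By Lemma 5,
$$\epsilon:=\sup|\psi-\psi_*|\le C(\varepsilon_0+r^{-1/2}).$$
Put $y=x-x_*$. The equations are quadratic, so $\|\operatorname{Hess}_{x_*}y\|\le C\epsilon r^{1/2}\|y\|$.

Write $y=y'+\mathbf d\phi$ with $\mathbf d^*y'=0$. The Hessian kills $\mathbf d\phi$, so (7) gives
$$\|\nabla y'\|+r^{1/2}\|y'\|\le C\epsilon r^{1/2}\|y\|.$$
The component of $y$ along $i\psi_*$ vanishes. Thus $\sqrt{2r}\,\phi|\psi_*|$ is minus the corresponding component of $y'$. Since $\psi_*$ has bounded derivatives,
$$r^{1/2}\|\phi\|\le C\|y'\|,\qquad r^{1/2}\|d\phi\|\le C(\|\nabla y'\|+\|y'\|).$$
Together these give $\|y\|\le C\epsilon\|y\|$. So $y=0$ when $\varepsilon_0$ is small. ∎

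**Lemma 7.** *Suppose $r_n\to\infty$ and $s_n\to s$, and there are noncanonical solutions at $p_n=(r_n,s_n)$ with bounded energy. Then $s\notin Z$.*

*Proof.* Let $E_0$ bound the energies. Define $V_n$ by $\iota_{V_n}\mathrm{vol}=\omega_{p_n}$. These fields converge smoothly to a field $V$ spanning $\ker\omega_s$. By Lemma 6 there are points $y_n$ with $u(y_n)>\varepsilon_0$, and we may assume $y_n\to y$.

Suppose the $V$-orbit of $y$ is not closed, and fix $T>0$. For large $n$, flowing a small normal disc $D$ at $y_n$ along $V_n$ gives an embedded flow box $[0,T]\times D$. Its geometry is bounded independently of $n$. In this box $\omega_{p_n}$ is pulled back from $D$, and $\mathrm{vol}=dt\wedge\omega_{p_n}$.

Write $r=r_n$. Let $\chi:D\to[0,1]$ equal $1$ for $|z|\le r^{-1/2}$, equal $0$ for $|z|\ge r^{-1/3}$, and be affine in $\log|z|$ in between. Then $\int_D|d\chi|^2\le C/\log r$. Put
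$$Q(t)=\int_{\{t\}\times D}\chi F.$$
The contribution of $G$ to $Q(t)$ is $O(r^{1/2}r^{-2/3})=o(1)$. We have $ru\ge-C$ everywhere, and $u\ge\varepsilon_0/2$ within distance $cr^{-1/2}$ of $y_n$. Hence $Q(0)\ge c_0-o(1)$, with $c_0>0$ independent of $T$.

Since $dF=0$ and $d\chi\wedge\omega_{p_n}=0$, Stokes' theorem gives
$$|Q(t)-Q(0)|\le\int_{[0,T]\times D}|d\chi\wedge G|\le C_T(E_0/\log r)^{1/2}=o(1).$$
Consequently
$$c_0T-o(1)\le\int_0^TQ\,dt=\int\chi\,r(u/h)\,\mathrm{vol}+o(1)\le CE_0+o(1),$$
with $C$ independent of $T$. This fails for large $T$. ∎

## 3. A spectral flow estimate linear in the energy

Let $\operatorname{gr}(x)$ be the number of negative eigenvalues of $\mathcal H_x$ relative to a fixed reference configuration, defined by spectral flow. Say that $x$ *has degree $j$* if
$$\operatorname{gr}(x)\le j\le\operatorname{gr}(x)+\dim\ker\mathcal H_x.$$
This is a closed condition on $x$. For nondegenerate irreducible solutions it gives the Floer grading, up to a fixed shift. A gauge transformation $g$ shifts degrees by $\pm\langle[g]\cup c_1(\mathfrak s),[Y]\rangle$, which is even [KM, §14.4].

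**Proposition 8.** *There is a fixed sign $\sigma$ such that every solution of degree $j$, reducible or not, satisfies*
$$\Big|j-\frac{\sigma}{4\pi^2}\operatorname{cs}(a)\Big|\le Cr^{1/2}E.$$

*Proof.* We deform $\psi$ to a nowhere zero spinor at a controlled cost in spectral flow. For such spinors the degree is topological.

**Step 1: nowhere zero spinors.** If $\zeta$ is nowhere zero, then $\mathcal H_{(a,m\zeta)}$ is invertible for large $m$, by (6). The resulting degree $n(\zeta)$ depends only on the homotopy class of $\zeta$.

We claim that, up to a universal sign, $n(\zeta_1)-n(\zeta_0)$ is the Euler number of $\mathbb S$ on $[0,1]\times Y$ relative to $\zeta_0$ and $\zeta_1$. This is the grading by plane fields of [KM, §28], and we recall the argument.

Cap both ends with connected spin$^c$ 4-manifolds over which the $\zeta_i$ extend without zeros. Such caps exist, because connected sums with $S^1\times S^3$ and $S^2\times S^2$ change the relative Euler number by $+1$ and $-1$. The pointwise algebra behind (6) applies equally to the linearized four-dimensional Seiberg–Witten operator and to its adjoint. So for large $m$ the index on each cap is zero. By additivity, the spectral flow on the cylinder is the index on the closed manifold. That index is the Euler number of $\mathbb S^+$, which proves the claim.

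On the cylinder use the connection $B_0-ita$, and put $\mathbf F=F_0+d(ta)$. The traceless part of the curvature is pulled back from $Y$. The Euler form is therefore $\mathbf F\wedge\mathbf F/4\pi^2$, whose integral is $\operatorname{cs}(a)/4\pi^2$.

For a unit spinor $\zeta$, the boundary term in the Gauss–Bonnet–Chern formula has two parts. One is cubic in $\nabla\zeta$, and the other is bilinear in $\nabla\zeta$ and the curvature. Fixing $\zeta_0$, we obtain
$$\Big|n(\zeta)-\frac{\sigma}{4\pi^2}\operatorname{cs}(a)\Big|\le C+C\int\big(|\nabla\zeta|^3+(1+|F|)|\nabla\zeta|\big).\tag{8}$$

**Step 2: the vortex region.** Put $N=r^{1/2}E$. For a small fixed $\varepsilon$, let
$$W=\{|u|\ge\varepsilon\}\cup\{|\nabla\psi|\ge\varepsilon r^{1/2}\}.$$
Off $W$ we have $|\psi|^2\ge h/2$ and $|F|\le2\varepsilon r$. Choose $\varepsilon$ so that, off $W$, the potential in (6) for $(a,m\Psi)$ is at least $cr$ for all $m\ge1$.

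By Lemma 5(2), the integral of $r|u|+|\nabla\psi|^2$ over the ball of radius $\frac12r^{-1/2}$ about any point of $W$ is at least $cr^{-1/2}$. Its integral over $Y$ is at most $CE$. So a maximal $r^{-1/2}$-separated subset of $W$ has at most $CN$ points. The balls $B_i$ of radius $r^{-1/2}$ about these points cover $W$. Put $W'=\bigcup 2B_i$.

**Step 3: removing the zeros.** We construct a spinor $\psi'$ with
$$\psi'=\psi\ \text{ off }W',\qquad c\le|\psi'|\le C,\qquad|\nabla\psi'|\le Cr^{1/2}.\tag{9}$$
As in Donaldson [D], divide the balls into a bounded number of families, each with disjoint doubles. Treat the families in turn. Trivialize $\mathbb S$ on each $2B_i$ by radial parallel transport, so that the connection matrix is $O(r^{1/2})$.

Suppose the current spinor obeys the upper bounds in (9), and has norm at least $\mu$ off $W$ and on the balls already treated. For $B_i$ in the next family, its image in $\mathbb R^4$ is a uniformly Lipschitz image of a unit 3-ball. The $\eta$-neighbourhood of this image has volume at most $C\eta$. So some vector $z_i$ with $|z_i|\le\mu/2$ lies at distance at least $c\mu^4$ from the image.

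Subtract $z_i$ times a cutoff function that equals $1$ on $B_i$ and is supported in $2B_i$. The hypothesis then holds with this family included and with $\mu$ replaced by $\min(\mu/2,c\mu^4)$. After boundedly many steps we obtain (9).

Take $\zeta=\psi'/|\psi'|$ in (8). The integral over $W'$ is at most $Cr^{3/2}\operatorname{vol}(W')\le CN$. The integral over the complement is at most
$$Cr^{1/2}\int(1+|\nabla\psi|^2+|F|)\le CN.$$
It remains to show that $|j-n(\zeta)|\le CN$.

**Step 4: the cost of the deformation.** By (6) and (9), there is a uniform $m_0\ge1$ such that the extended Hessian at $(a,m\sqrt{2r}\,\psi')$ is invertible for all $m\ge m_0$. For $t\in[0,1]$, let $\mathcal H_t$ be the extended Hessian at
$$\big(a,\ \sqrt{2r}\,((1-t)\psi+tm_0\psi')\big).$$
At $t=1$ the degree is $n(\zeta)$. For every $t$, the potential in (6) is at least $cr$ off $W'$ and at least $-Cr$ on $W'$.

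Cover $W'$ by at most $C_\epsilon N$ balls of radius $\epsilon r^{-1/2}$, with overlap bounded independently of $\epsilon$. Consider the sections $y$ that have mean zero on each ball, in its radial trivialization. For small $\epsilon$, the Poincaré inequality gives
$$\int_{W'}|y|^2\le C\epsilon^2r^{-1}\|\nabla y\|^2.$$
Fix $\epsilon$ small. Then (6) gives $\|\mathcal H_ty\|\ge2c_1r^{1/2}\|y\|$ on a subspace of codimension at most $CN$. So $\mathcal H_t$ has at most $CN$ eigenvalues in $[-c_1r^{1/2},c_1r^{1/2}]$.

Finally, $\|\mathcal H_t-\mathcal H_{t'}\|_{\mathrm{op}}\le Cr^{1/2}|t-t'|$. Divide $[0,1]$ into boundedly many intervals on which this is less than $c_1r^{1/2}$. Each interval contributes at most $CN$ to the spectral flow, and $\dim\ker\mathcal H_0\le CN$. Hence $|j-n(\zeta)|\le CN$. ∎

**Corollary 9.** *Fix a finite set of degrees. At every solution having one of these degrees, the partial derivatives of $L_p/r$ satisfy*
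$$-CE\le\partial_s(L_p/r)\le-cE+C,\qquad|\partial_r(L_p/r)|\le Cr^{-3/2}E.$$

*Proof.* Differentiate with $(a,\Psi)$ fixed, and use $D_a\Psi=0$ and $\int|F|\le CE$. This gives
$$\partial_s(L_p/r)=-\int\lambda_s\wedge F+O(1+E/r),\qquad\partial_r(L_p/r)=-\frac{\operatorname{cs}(a)}{2r^2}+O(E/r^2).$$
Since $\lambda_s\wedge\omega_p\ge c\,\mathrm{vol}$, Lemma 5 gives $\int\lambda_s\wedge F\ge cE-C-CE^{1/2}$. Proposition 8 gives $|\operatorname{cs}(a)|\le Cr^{1/2}E$. ∎

## 4. Floer complexes and continuation

We use the transversality, compactness and gluing theory of [KM], with $\mathbb F_2$ coefficients. The periods of $L_p$ vary with $r$, so we prove the energy bound needed for continuation maps. In this section constants may depend on a compact set of parameters.

Let $P=[r_0,\infty)\times[-\delta,\delta]$. If $[\omega]\ne0$, take $r_0$ so large that $r[\omega]\ne\pi c_1(\mathfrak s)$ for all $r\ge r_0$. There are then no reducible solutions.

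Let $q_p$, $p\in P$, be a smooth family of small functions from a large Banach space of tame perturbations [KM, §11.6]. From now on, *critical point* refers to $L_p+q_p$, and degrees are computed with its Hessian. Define the *action*
$$\mathcal A_p=(L_p+q_p)/r-f(p),$$
where the smooth function $f$ will be chosen in §5.

We divide only by those gauge transformations $g$ with $[g]\cup c_1(\mathfrak s)=0=[g]\cup[\omega]$. Action and degree are well defined on this quotient. The remaining degree-preserving gauge transformations form a group $\Gamma$. It shifts the action by an injective homomorphism $\Gamma\to\mathbb R$ that is independent of $p$. Let $\Lambda$ be the corresponding Novikov field over $\mathbb F_2$.

Suppose $q_p$ is admissible, meaning that critical points and trajectories are regular.

* If $[\omega]\ne0$, let $C_j(p)$ consist of the formal sums of degree $j$ critical points with finitely many terms above any given action. This is the complex for a non-exact perturbation [KM, §§29–30]. Each $C_j(p)$ is finite-dimensional over $\Lambda$.
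* If $[\omega]=0$, we use only torsion $\mathfrak s$. Then $\Lambda=\mathbb F_2$, and $C_*(p)$ is one of the complexes $\check C_*,\hat C_*$ of [KM, §22]. We will use the action only in a degree that has no reducible generators. In such a degree, continuation maps count irreducible trajectories.

For a chain $z$, let $\ell(z)$ be the largest action occurring in it, with $\ell(0)=-\infty$. The differential does not increase $\ell$. By finite-dimensionality, any $\Lambda$-linear map increases $\ell$ by at most a constant. It follows that $\ell$ is bounded below on the cycles in a nonzero homology class: apply a linear functional that kills boundaries and equals $1$ on the class.

Put $\theta(a)=\int a\wedge F_0$. It vanishes if $c_1(\mathfrak s)$ is torsion. Otherwise it is circle-valued modulo the full gauge group, and we require:

**(G)** For no $p\in P$ does $\theta$ map the critical set onto the circle.

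This holds for generic families $q$. Indeed, fix three distinct points of the circle. The map $\theta$ is a submersion, and perturbations can be varied independently at distinct irreducible configurations [KM, §11.2]. By Sard–Smale, the triples of critical points with a common parameter and these three $\theta$-values form a manifold of dimension $2-3<0$.

A *trajectory from $p$ to $p'$* is a downward gradient trajectory $x(t)$ of $L_{p(t)}+q_{p(t)}$, with critical limits $x_\pm$. Here $p(t)$ traverses the segment from $p$ to $p'$ during $0\le t\le1$, with a fixed smooth parametrization, and is constant otherwise. Put $\mathcal D=\int\|\dot x\|^2dt$.

**Lemma 10.** *Let $p_0\in P$.*

1. *There is a neighbourhood of $p_0$ such that, for $p,p'$ in it and $x_-$ of degree $j$,*
$$\mathcal A_{p'}(x_+)-\mathcal A_p(x_-)\le C_j|p-p'|-c\,\mathcal D.$$
2. *Let $y(p)$ be a branch of nondegenerate irreducible critical points near $p_0$. There is $\hbar>0$ such that, for $p,p'$ close enough to $p_0$, a trajectory that starts at $y(p)$ and has $\mathcal D<\hbar$ ends at $y(p')$.*

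*Proof.* Write $\operatorname{grad}$ for the gradient of $L_p+q_p$. By (2),
$$\|{*F}+\tfrac12\tau(\Psi)\|^2+\|D_a\Psi\|^2=\|F\|^2+\|\nabla\Psi\|^2+\tfrac14\int\big(|\Psi|^4+\mathrm{scal}\,|\Psi|^2\big).$$
Tame perturbations have gradient of norm at most $C(1+\|\Psi\|)$. So every configuration satisfies
$$\|F\|^2+\|\nabla\Psi\|^2+\int|\Psi|^4\le C(1+\|\operatorname{grad}\|^2).\tag{10}$$

This has two consequences. First, a sequence with $\|\operatorname{grad}\|\to0$ and $p\to p_0$ is bounded in $L^2_1$ modulo gauge. A subsequence converges, weakly in $L^2_1$ and strongly in $L^5$, to a critical point. Hence, for $p$ near $p_0$, the gradient is bounded below outside any given $L^2$-neighbourhood of the critical set at $p_0$.

Second, $\operatorname{cs}(a)=\int a\wedge da+2\theta(a)$ and $|\int a\wedge da|\le C\|da\|^2$. So (10) gives
$$|\partial_p\mathcal A_p(x)|\le C\big(1+\|\operatorname{grad}\|^2+|\theta(x)|\big).\tag{11}$$

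We now bound $\theta$ along a trajectory when $c_1(\mathfrak s)$ is not torsion. The critical set is compact modulo gauge, and gauge transformations shift $\theta$ and the degree proportionally. Thus $|\theta(x_-)|\le C_j$.

By (G), there is an arc of the circle over which $\|\operatorname{grad}\|\ge c$. Over this arc, $|\dot\theta|\le C\|\dot x\|\le C'\|\dot x\|^2$. Each full turn of $\theta$ therefore contributes a definite amount to $\mathcal D$. Hence $|\theta(x(t))|\le C_j+C\mathcal D$ for all $t$.

Integrate $\frac d{dt}\mathcal A=-\|\dot x\|^2/r+\partial_p\mathcal A\cdot\dot p$ and use (11). The result is
$$\mathcal A_{p'}(x_+)-\mathcal A_p(x_-)\le-2c\,\mathcal D+|p-p'|(C_j+C\mathcal D).$$
This gives item 1, on a neighbourhood independent of $j$.

For item 2, take a small $L^2$-annulus around $y(p_0)$ in the quotient. The gradient is bounded below on it, so crossing it contributes at least some $\hbar>0$ to $\mathcal D$. The only critical point at $p'$ that it encloses is $y(p')$. ∎

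By item 1, $\mathcal D$ is bounded once $x_-$ is fixed and the action of $x_+$ is bounded below. With (10), this is the bound needed for compactness up to breaking and for Novikov finiteness. The same proof applies to the families that define chain homotopies.

The constructions of [KM, §§24–26, 31] therefore give degree-preserving chain maps between the complexes at nearby parameters. On homology these maps satisfy the composition law, and they equal the identity when $p=p'$. Since $P$ is simply connected, composing them along a path gives an isomorphism that depends only on the endpoints. We write $H_j(\mathfrak s)$ for the resulting group, which is independent of $p$ and $q$.

As usual, regularity at subdivision points and along continuation trajectories requires auxiliary perturbations. We choose them after the subdivision, so small that their total effect on the action estimates is as small as we wish. We omit them from the notation.

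**Lemma 11.** *Let $p(t)$, $0\le t\le1$, be a piecewise smooth path with admissible endpoints. Suppose that its degree $j$ critical points are all irreducible, and are all nondegenerate for almost every $t$. Suppose that they satisfy $\partial_t\mathcal A_{p(t)}\le m(t)$, where $m$ is bounded and measurable.*

*Given $\epsilon>0$, the composite continuation map $\Phi$ of any sufficiently fine subdivision satisfies*
$$\ell(\Phi z)\le\ell(z)+\int_0^1m\,dt+\epsilon\qquad(z\in C_j).$$
*If moreover $m=0$, and $y(t)$ is a branch of nondegenerate degree $j$ critical points of action $0$, then $y(1)$ has coefficient $1$ in $\Phi y(0)$.*

*Proof.* The times at which some degree $j$ critical point is degenerate form a compact null set. Enclose it in an open set $O$ of small measure. By Lemma 10(1), the subintervals contained in $O$ raise the action by at most $C|O|$ in total. Their contribution to $\int|m|$ is also at most $C|O|$.

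Every other subinterval $I'$ meets the compact complement of $O$. Near that complement, the degree $j$ critical points form finitely many nondegenerate branches modulo $\Gamma$. So Lemma 10(2) holds there with a uniform $\hbar$.

A trajectory whose ends lie on the same branch changes the action by at most $\int_{I'}m$. Any other trajectory changes it by at most $C|I'|-c\hbar$, which is less than $\int_{I'}m$ for a fine subdivision. Summing proves the first claim.

For the second claim, consider a sequence of trajectories from $y(0)$ to $y(1)$, one for each subinterval. If some step leaves the branch $y$, it lowers the action by a definite amount, independent of the subdivision. The other steps raise it by an arbitrarily small total. This is impossible, since both ends have action $0$.

So every step joins $y(t_i)$ to $y(t_{i+1})$. By Lemma 10(1), such trajectories have $\mathcal D\to0$ as the mesh tends to zero. They therefore converge to the constant trajectory, which is regular. By the implicit function theorem there is exactly one at each step. ∎

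## 5. Only the canonical solution survives

Let $k_*$ be the degree of $x_*(p)$. By Lemma 6 it is independent of $p$.

Suppose first that $[\omega]=0$ and $\mathfrak s$ is torsion. We must choose between $\check C$ and $\hat C$. A reducible solution has $da=r\omega_s+da_*$ and $E\le Cr$. By Proposition 8, its degrees are
$$\frac{\sigma}{4\pi^2}\,r^2\operatorname{hel}(s)+O(r^{3/2}).$$
Up to a bounded shift, the boundary-stable generators over a reducible lie above its degree, and the boundary-unstable generators lie below it. The complex $\check C$ uses only the former, and $\hat C$ uses only the latter.

Choose $\check C$ if $\sigma\operatorname{hel}(0)>0$, and $\hat C$ otherwise. Then, for large $r_0$ and small perturbations, any fixed degree contains no reducible critical points and no reducible generators.

**Proposition 12.** *Under the standing assumption that $Z$ has positive measure:*

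**(A)** *If no canonical solution for $\mathfrak s$ has degree $k$, then $H_k(\mathfrak s)=0$.*

**(B)** *If $[\omega]\ne0$, then $H_{k_*}(\mathfrak s_*)\ne0$.*

*Proof.* Let $J=\{k\}$ in case (A), and $J=\{k_*-1,k_*,k_*+1\}$ in case (B). Gauge transformations shift degrees by even integers. So canonical solutions with degree in $J$ occur only in case (B), and only in degree $k_*$.

If $\mathfrak s=\mathfrak s_*$, choose $f$ so that $x_*(p)$ has action $0$. After perturbing, use its nondegenerate continuation in the same way, and keep the name $x_*(p)$. If $\mathfrak s\ne\mathfrak s_*$, put $f=0$.

**Step 1: the differential inequality.** Define
$$e(p)=\min\big(r,\ \inf\{E(x):x\text{ is a noncanonical solution at }p\}\big).$$
This function is lower semicontinuous, by compactness and Lemma 6. By Lemma 7,
$$e(r,s)\to\infty\quad\text{as }r\to\infty,\qquad\text{for each }s\in Z.\tag{12}$$
Since $0\in Z$, Lemma 7 also shows that $\inf_Pe$ is as large as we wish once $\delta$ is small and $r_0$ is large.

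Take $q=0$ for the moment. Apply Corollary 9 to a noncanonical solution with degree in $J$. If $\mathfrak s=\mathfrak s_*$, apply it also to $x_*$, which has $E=1$, to bound the derivatives of $f$. When $\inf_Pe$ is large, the additive constants are absorbed. Every noncanonical solution over $P$ with degree in $J$ then satisfies
$$\partial_s\mathcal A\le-c\,e(p),\qquad|\partial_r\mathcal A|\le Kr^{-3/2}|\partial_s\mathcal A|.\tag{13}$$

Halve $c$ and double $K$, and fix these constants and $\delta$. By compactness, (13) persists for the noncanonical critical points with degree in $J$, provided $q_p$ and its first derivatives in $p$ are smaller than a suitable positive continuous function of $p$. The canonical critical points with degree in $J$ have $\partial_p\mathcal A=0$.

**Step 2: the paths.** Put $\eta=2Kr_0^{-1/2}$. Since $0$ is a density point of $Z$, we can increase $r_0$ so that both intervals
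$$I_-=[-\delta+\eta,-\eta],\qquad I_+=[\eta,\delta-\eta]$$
meet $Z$ in positive measure. Put $b_\pm=(r_0,\pm\delta)$ and $b_0=(r_0,0)$.

For each integer $R>r_0$, define a path from $b_-$ to $b_0$ and a path from $b_0$ to $b_+$. Along each path $s$ increases, and there are three legs:

1. $r$ increases from $r_0$ to $R$, with $ds=Kr^{-3/2}|dr|$;
2. $r$ stays equal to $R$;
3. $r$ decreases to $r_0$, with $ds=Kr^{-3/2}|dr|$.

The first and third legs each change $s$ by less than $\eta$. So the middle leg covers $I_-$ or $I_+$, respectively, whatever the value of $R$.

Now choose $q$ as small as Step 1 requires, admissible at the three base points, and generic elsewhere. Then (G) holds. Also, the irreducible critical points over the interior of each leg of these countably many paths form a 1-manifold. By Sard's theorem they are nondegenerate at almost every time.

By (13), $\partial_t\mathcal A\le0$ along all three legs, at every critical point with degree in $J$. On the middle leg, the noncanonical ones satisfy $\partial_s\mathcal A\le-c\,e(R,s)$. By (12) and Fatou's lemma,
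$$M_R:=c\min_\pm\int_{I_\pm}e(R,s)\,ds\longrightarrow\infty.$$
Lemma 11 now gives continuation maps
$$C_*(b_-)\xrightarrow{\ \Phi_R^-\ }C_*(b_0)\xrightarrow{\ \Phi_R^+\ }C_*(b_+).$$
In every degree in $J$ they raise $\ell$ by at most $1$. In every degree in $J$ that contains no canonical critical point, they satisfy
$$\ell(\Phi_R^\pm z)\le\ell(z)-M_R+1.\tag{14}$$
The three complexes and the induced isomorphisms on homology are independent of $R$.

**Step 3: proof of (A).** Suppose $z\in C_k(b_0)$ represents a nonzero class. The cycles $\Phi_R^+z$ all represent the same nonzero class, so $\ell$ is bounded below on them. This contradicts (14).

**Step 4: proof of (B).** Apply the second part of Lemma 11 to the concatenation of the two paths. For fine subdivisions, $x_*(b_+)$ has coefficient $1$ in $\Phi_R^+\Phi_R^-x_*(b_-)$. Writing $x_*$ for $x_*(b_-)$, we get
$$\ell(\Phi_R^+\Phi_R^-x_*)\ge0.\tag{15}$$

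Suppose $H_{k_*}(\mathfrak s_*)=0$. Then there are $\Lambda$-linear maps $S_0,S_1$, independent of $R$, with $\mathrm{id}=\partial S_0+S_1\partial$ on $C_{k_*}(b_0)$. Hence
$$\Phi_R^+\Phi_R^-x_*=\partial\,\Phi_R^+S_0\Phi_R^-x_*+\Phi_R^+S_1\Phi_R^-\,\partial x_*.$$
In the first term $\Phi_R^+$ acts in degree $k_*+1$. In the second term $\Phi_R^-$ acts in degree $k_*-1$. By (14), both terms have $\ell\le C-M_R$, with $C$ independent of $R$. This contradicts (15) for large $R$. ∎

## 6. Proofs of the main results

We use four known facts about a closed connected oriented 3-manifold $Y$.

**(F1)** If $c_1(\mathfrak s)$ is torsion, the homologies of $\check C_*$ and $\hat C_*$ are each nonzero in infinitely many degrees [KM, §35.1]. The integral groups have positive rank in infinitely many degrees, so this holds over $\mathbb F_2$.

**(F2)** A perturbation is *negatively monotone* if the periods of the perturbed functional are a negative multiple of the unperturbed periods. For all but finitely many non-torsion $\mathfrak s$, the Floer homology of such a perturbation is isomorphic to the balanced group $\overline{HM}_*(Y,\mathfrak s,c_b)$; see [KM, §§31.1, 31.5] and compare [LT, Corollary 1.5]. The latter group is nonzero over every coefficient ring; see [CGPZ] and [CGPPZ, §2.1].

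**(F3)** If $b_1(Y)\ge2$, the signed count $SW_Y(\mathfrak s)$ of critical points is independent of the generic perturbation. Up to sign, $\sum_{\mathfrak s}SW_Y(\mathfrak s)$ is the sum of the coefficients of the Alexander polynomial [MT]. This sum vanishes when $b_1(Y)>3$; see [Tu, §II.5.2 and Chapter IX] and [FV].

**(F4)** If $Y$ is irreducible with infinite fundamental group, and $b_1$ is bounded on its finite covers, then $Y$ is a Euclidean, Nil or Sol manifold. This follows from geometrization and the work of Agol and others; see [AFW].

### Proof of Theorem 1

Assume that $Z$ has positive measure.

*The class $[\omega]$ is nonzero.* Otherwise take any torsion $\mathfrak s$. By Proposition 12(A), $H_*(\mathfrak s)$ is supported in at most one degree. This contradicts (F1).

*The class $[\omega]$ is irrational.* Otherwise there are infinitely many $\mathfrak s$ with $\pi c_1(\mathfrak s)=t[\omega]$ for some $t>0$. For these, $\Lambda=\mathbb F_2$. The periods of $L_p$ are given by the class
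$$\pi c_1(\mathfrak s)-r[\omega]=(1-r/t)\,\pi c_1(\mathfrak s),$$
so the perturbation is negatively monotone for $r>t$. By (F2), $H_*(\mathfrak s)\ne0$ for some $\mathfrak s\ne\mathfrak s_*$. This contradicts Proposition 12(A). In particular, $b_1(Y)\ge2$.

*Every finite cover has $b_1\le3$.* Up to sign, $SW_Y(\mathfrak s)$ is the Euler characteristic of $H_*(\mathfrak s)$ over $\Lambda$, with degrees taken modulo the gauge shifts. By Proposition 12, this homology vanishes for $\mathfrak s\ne\mathfrak s_*$. For $\mathfrak s_*$ it is nonzero and lies in a single class of degrees. So exactly one $SW_Y(\mathfrak s)$ is nonzero, and (F3) gives $b_1(Y)\le3$. A level without closed characteristics has none in any finite cover. The same bound therefore holds for every connected finite cover of $Y$.

*Identification of $Y$.* Suppose $Y$ were a nontrivial connected sum. By residual finiteness and $b_1(Y)>0$, its fundamental group would surject onto $\mathbb Z*G$ for some nontrivial finite group $G$. That group is virtually free of rank at least two, so $b_1$ would be unbounded on finite covers. Thus $Y$ is prime, and it is irreducible because $b_1(S^1\times S^2)=1$.

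Now (F4) applies. The closed orientable Euclidean, Nil and Sol manifolds with $b_1\ge2$ are exactly the principal circle bundles over $T^2$.

*The converse.* On $T^3$, represent the irrational class by a constant form $\omega$. Its kernel is a line field of irrational direction, so it has no closed leaf. Choose a constant 1-form $\lambda$ with $\lambda\wedge\omega\ne0$.

On a nontrivial bundle with connection form $\vartheta$, every class has a representative $\omega=\vartheta\wedge(a\,dx+b\,dy)$. The class is irrational exactly when $a$ and $b$ are rationally independent. The characteristics then project to lines of irrational slope in $T^2$, so none is closed. Take $\lambda=-b\,dx+a\,dy$.

In both cases $\Omega=ds\wedge\lambda+\omega$ is symplectic and has $Z=I$. ∎

### Proof of Corollary 2

The rational second homology of a principal circle bundle over $T^2$ is spanned by embedded tori. So the hypothesis excludes the exceptional case of Theorem 1. The compact regular components of the levels of $H$ are covered by countably many collars on which $H$ is the coordinate $s$. Apply Theorem 1 to each collar, and Sard's theorem to the critical values. ∎

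### Proof of Corollary 3

Zehnder's aperiodic form on $T^4$ can be deformed to a nearby rational symplectic form. By Corollary 2, the rational form is not aperiodic.

For the conjecture, let $X$ be a compact quotient of the complex 2-ball by a torsion-free lattice. The holomorphic Euler characteristic $\chi(\mathcal O_X)$ is positive and multiplicative under finite covers, and $b^+\ge2\chi(\mathcal O_X)-1$. After passing to a finite cover, we may therefore assume $b^+(X)>1$.

The Kähler surface $X$ is aspherical, and every abelian subgroup of $\pi_1X$ is cyclic. So every map $T^2\to X$ factors up to homotopy through a circle. All tori in $X$ thus have zero area for every symplectic form. By Corollary 2, no symplectic form on $X$ is aperiodic. ∎

### Proof of Corollary 4

Let $V$ be the vector field and put $\omega=\iota_V\mathrm{vol}$. After adding a $C^\infty$-small closed form, we may assume that $[\omega]$ is rational. Choose $\lambda$ with $\lambda\wedge\omega>0$. The form $\omega+d(s\lambda)$ is symplectic for small $|s|$. By Theorem 1, for almost every small $s$, the volume-preserving field dual to $\omega+s\,d\lambda$ has a periodic orbit. ∎
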